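\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{fact}[thm]{Fact}
\newtheorem{hypothesis}[thm]{Hypothesis}
\newtheorem{question}[thm]{Question}

\newcommand{\K}{\mathbf{K}}
\newcommand{\Test}{\mathcal{T}}
\newcommand{\lea}{\le_{\K}}
\newcommand{\LS}{\operatorname{LS}}
\newcommand{\Cat}{\operatorname{Cat}}
\newcommand{\At}{\operatorname{At}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\rest}{\upharpoonright}
\newcommand{\seq}[1]{\langle #1 \rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ll}{\mathbb{L}}

\title[Shelah's categoricity conjecture and GCH]{Any instance of GCH refutes Shelah's categoricity conjecture for abstract elementary classes}
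\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Shelah's categoricity conjecture says that an abstract elementary class with Löwenheim-Skolem-Tarski number $\lambda$ which is categorical in one cardinal $\mu \ge \beth_{(2^\lambda)^+}$ is categorical in all such cardinals. For every infinite cardinal $\lambda$ we construct, in ZFC, an abstract elementary class with Löwenheim-Skolem-Tarski number $\lambda$ which is categorical on an end segment of cardinals but nowhere in $(\lambda, \beth_{\lambda^{++}}]$. Hence the conjecture is false as soon as the generalized continuum hypothesis (GCH) holds at a single cardinal. In particular it is refuted by the existence of a strongly compact cardinal, by the proper forcing axiom, and by the nonexistence of $0^\sharp$. A counterexample was previously known only under the continuum hypothesis. We also show, answering a question of Vasey, that the threshold cannot be lowered for classes with amalgamation and joint embedding.
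\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Motivation}

A class of structures is \emph{categorical} in a cardinal $\mu$ if it has exactly one member of cardinality $\mu$ up to isomorphism. Morley \cite{morley} proved that a countable first-order theory is categorical either in all uncountable cardinals or in none. His theorem contains two pieces of information. First, categoricity is eventually constant. Second, it becomes constant right after $\aleph_0$, the cardinal at which the existence of one model already guarantees the existence of arbitrarily large ones.

For an abstract elementary class (AEC) $\K$ with Löwenheim-Skolem-Tarski number $\LS(\K) = \lambda$, the corresponding bound for existence is the \emph{Hanf number}
\[
h(\lambda) := \beth_{(2^\lambda)^+}.
\]
This paper is about whether the Hanf number also controls categoricity.

\subsection{Shelah's categoricity conjecture}

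The main test question of the subject predicts that it does. See \cite[6.14]{sh702} and \cite[N.4.3]{shbook}. We use the formulation of \cite[Conjecture 1.3]{vasey}.

\begin{conjecture}[Shelah's categoricity conjecture for AECs]\label{conj}
Let $\K$ be an AEC and let $\lambda := \LS(\K)$. If $\K$ is categorical in \emph{some} $\mu \ge h(\lambda)$, then $\K$ is categorical in \emph{every} $\mu' \ge h(\lambda)$.
\end{conjecture}

We say that the conjecture \emph{fails at $\lambda$} if it has a counterexample with $\LS(\K) = \lambda$. The \emph{eventual} categoricity conjecture is the weaker statement in which $h$ is replaced by some unspecified function.

There is considerable evidence for Conjecture \ref{conj}. Shelah \cite{sh394} showed that in an AEC with amalgamation, categoricity in a high enough successor transfers down to $h(h(\lambda))$. Vasey \cite[Corollary 11.3]{vasey} proved the conjecture itself for AECs with amalgamation, assuming that $2^\theta < 2^{\theta^+}$ for all infinite $\theta$. Large cardinals have long served as a substitute for amalgamation \cite{makkai-shelah, boney}, and Shelah and Vasey \cite{shva} derived the eventual conjecture from a proper class of strongly compact cardinals. A recent preprint \cite{oai-eventual} gives a proof of the eventual conjecture in ZFC.

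\subsection{The obstruction under CH}

The first negative result is also recent. Assuming the continuum hypothesis (CH), the preprint \cite{oai-ch} shows that Conjecture \ref{conj} fails at $\aleph_0$. So the conjecture is not a theorem of ZFC.

Several possibilities remained. The conjecture might follow from a forcing axiom, since these contradict CH. It might be forced over the constructible universe by enlarging the continuum. Or the failure might be a peculiarity of countable models, with the conjecture holding at all uncountable $\lambda$, or at all sufficiently large $\lambda$. The construction of \cite{oai-ch} does not decide this, since it depends on the uniqueness of the countable dense linear order without endpoints. We show that none of these possibilities occurs.

\subsection{Main results}

Write $\Cat(\K)$ for the \emph{categoricity spectrum} of $\K$, the class of cardinals $\mu \ge \LS(\K)$ in which $\K$ is categorical. The following is a theorem of ZFC.

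\begin{thm}[Main theorem]\label{main}
Let $\lambda$ be an infinite cardinal and let $\kappa \le 2^\lambda$ be a cardinal of cofinality $\lambda^+$ (for example, $\kappa = \lambda^+$). There are an AEC $\K$ with $\LS(\K) = \lambda$ and a cardinal $\chi$ such that
\[
\Cat(\K) = \{\lambda\} \cup [\chi, \infty) \qquad \text{and} \qquad \beth_{\kappa^+} < \chi \le h(\lambda^+).
\]
\end{thm}

Thus Conjecture \ref{conj} fails at $\lambda$ whenever $\cf(2^\lambda) = \lambda^+$, and in particular whenever $2^\lambda = \lambda^+$. It matters that $\lambda$ may be singular. While CH is easily changed by forcing, GCH at singular strong limit cardinals is not: it holds above a strongly compact cardinal, and its failure requires inner models with large cardinals. We obtain:

\begin{cor}\label{main-cor}
Each of the following implies that Conjecture \ref{conj} is false.
\begin{enumerate}
\item $2^\lambda = \lambda^+$ for at least one infinite cardinal $\lambda$.
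\item There is a strongly compact cardinal.
\item $0^\sharp$ does not exist.
\item The proper forcing axiom.
\end{enumerate}
In cases (2) and (3), the conjecture fails at a proper class of cardinals.
\end{cor}

So the large cardinal axiom from which Shelah and Vasey derived the eventual conjecture refutes the sharp one. Moreover, under GCH the amalgamation hypothesis in Vasey's theorem cannot be dropped at any value of $\LS(\K)$.

We do \emph{not} obtain a refutation in ZFC alone. Foreman and Woodin \cite{fw} showed that GCH can fail everywhere, and we do not know whether Conjecture \ref{conj} can hold in such a universe. Section \ref{aux-sec} explains why a different kind of example would be needed there.

Our second result concerns classes with amalgamation. Vasey \cite[Example 9.10]{vasey} lists examples whose categoricity spectrum starts arbitrarily high below the Hanf number, but these fail joint embedding. He asks \cite[Remark 9.11]{vasey} whether, with joint embedding, categoricity above $\LS(\K)^{+\omega}$ implies categoricity everywhere above $\LS(\K)$. It does not (Theorem \ref{jep-thm}).

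\subsection{Methods}

Start with a class $\Test$ of structures of bounded size. A model of our AEC has a set $X$ and a subset $T$, and it encodes a structure $R_t$ on $X$ for each $t \in T$. When $|T| = \lambda$, the isomorphism type of the model does not depend on the encoded structures at all. An \emph{inclusion} of one model in another does determine them, for the new $t$ and on the old part of $X$. We call the inclusion strong if all these structures lie in $\Test$. Models with $|T| = \lambda$ are then unconstrained. A model with $|T| > \lambda$ belongs to $\Test$ ``at almost every $t$''. This still bounds its size, but the bound can exceed the Hanf number.

This strategy is taken from \cite{oai-ch}. So are the use of bit matrices modulo changes in rows and columns, and the use of a long increasing sequence of functions to approximate ranks. Finite-support torsors go back to Hart and Shelah \cite{hs}, and coding the cumulative hierarchy goes back to Morley \cite{morley-omit}.

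Two changes are needed to reach uncountable $\lambda$. First, \cite{oai-ch} bounds the analog of $T$ by making it a dense linear order with countable bounded intervals. For uncountable $\lambda$, such orders come in several cofinalities, which destroys categoricity. We put no structure on $T$ and instead make it a part of $X$, so that the tests bound $T$ as well. Second, we index rows by the finite subsets of $\lambda$, as in the usual construction of a regular filter. This lets finite changes in each row erase $\lambda$-many columns (Lemma \ref{hiding}), whatever the cofinality of $\lambda$ is.

The proof of Theorem \ref{main} is self-contained except for Morley's theorem on indiscernibles (Fact \ref{morley-fact}). It uses no result of \cite{oai-ch} or \cite{oai-eventual}.

\section{Preliminaries}

\subsection{Set-theoretic notation}

Throughout, $\lambda$ is a fixed infinite cardinal. We identify $2 = \{0,1\}$ with the field with two elements. We write $V_\alpha$ for the levels of the cumulative hierarchy and $\rk(x)$ for the rank of a set $x$. Recall that $|V_\alpha| = \beth_\alpha$ for $\alpha \ge \omega^2$.

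A property holds for \emph{almost all} members of a set if it fails for at most $\lambda$ of them. For ordinal-valued functions $f, g$ on $\lambda^+$, we write $f <^\ast g$ if $f(t) < g(t)$ for almost all $t < \lambda^+$. The next fact is well known.

\begin{fact}\label{chain-fact}
If $\kappa$ is a cardinal of cofinality $\lambda^+$, then there is a $<^\ast$-increasing sequence $\seq{f_\beta : \beta < \kappa^+}$ of functions from $\lambda^+$ to $\kappa$.
\end{fact}
\begin{proof}
Let $\seq{\xi_t : t < \lambda^+}$ be an increasing sequence of infinite ordinals cofinal in $\kappa$. Set $\kappa_t := |\xi_t|^+$, a regular cardinal which is at most $\kappa$. Given functions $g_\xi \in \prod_t \kappa_t$ for $\xi < \kappa$, let $g(t) := \sup \{g_\xi(t) + 1 : \xi < \xi_t\}$. Then $g \in \prod_t \kappa_t$ and $g_\xi <^\ast g$ for all $\xi < \kappa$. So we can choose $f_\beta \in \prod_t \kappa_t$ by recursion on $\beta < \kappa^+$.
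\end{proof}

\subsection{Abstract elementary classes}

We write $M \subseteq N$ if $M$ is a substructure of $N$, and $\|M\|$ for the cardinality of $M$. All vocabularies are finitary and all structures are nonempty. The following definition is due to Shelah \cite{sh88}.

\begin{defin}
An \emph{abstract elementary class} is a pair $\K = (K, \lea)$, where $K$ is a class of structures in a vocabulary $\tau$ and $\lea$ is a partial order on $K$ contained in $\subseteq$. Both are invariant under isomorphisms, and they satisfy:
\begin{enumerate}
\item Coherence: if $M_0 \subseteq M_1 \lea M_2$ and $M_0 \lea M_2$, then $M_0 \lea M_1$.
\item Chain axioms: let $\seq{M_i : i < \delta}$ be $\lea$-increasing, $\delta > 0$, with union $M$. Then $M \in K$ and $M_i \lea M$ for all $i < \delta$. If $M_i \lea N$ for all $i < \delta$, then $M \lea N$.
\item Löwenheim-Skolem-Tarski axiom: there is $\theta \ge |\tau| + \aleph_0$ such that every subset $A$ of any $N \in K$ is contained in some $M \lea N$ with $\|M\| \le |A| + \theta$. The least such $\theta$ is $\LS(\K)$.
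\end{enumerate}
\end{defin}

We use Morley's method in the following form.

\begin{fact}[{\cite{morley-omit}, \cite[VII.5]{shc}}]\label{morley-fact}
Let $\theta$ be an infinite cardinal and let $A$ be a structure in a vocabulary of size at most $\theta$, with $\|A\| \ge h(\theta)$. For every infinite linear order $I$ there is a structure $B$, generated by distinct elements $\seq{b_i : i \in I}$, with the following property. For each $n \ge 1$, all increasing $n$-tuples of the $b_i$ have the same quantifier-free type, and this type is realized in $A$.
\end{fact}

\section{Test classes and approximations}

In this section we isolate the combinatorial reason why the Hanf number is too small. A class of structures may be bounded below $h(\lambda)$ and yet contain, in an approximate sense, structures of size $h(\lambda)$.

\begin{defin}
A \emph{test class} is an isomorphism-closed class $\Test$ of structures in a nonempty relational vocabulary $\sigma$, with $|\sigma| \le \lambda$, such that:
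\begin{enumerate}
\item A $\sigma$-structure is in $\Test$ if and only if all its finite substructures are.
\item The cardinalities of the members of $\Test$ are bounded.
\end{enumerate}
\end{defin}

In particular, a test class is closed under substructures and under unions of chains.

\begin{defin}\label{approx-def}
Let $\Test$ be a test class. A \emph{$\Test$-approximation} on a set $X$ is a sequence $\seq{R_t : t < \lambda^+}$ of $\sigma$-structures with universe $X$ such that, for every nonempty finite $u \subseteq X$, we have $R_t \rest u \in \Test$ for almost all $t < \lambda^+$.
\end{defin}

The exceptional set may depend on $u$, so none of the structures $R_t$ need belong to $\Test$. Nevertheless, approximations cannot be arbitrarily large.

\begin{lem}\label{upper}
If $\Test$ is a test class and $|X| \ge h(\lambda^+)$, then there is no $\Test$-approximation on $X$.
\end{lem}
\begin{proof}
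Suppose that $\seq{R_t : t < \lambda^+}$ is one. View it as a single structure $A$ on $X$, whose vocabulary consists of $\lambda^+$ disjoint copies of $\sigma$. Let $I$ be an infinite linear order larger than every member of $\Test$, and let $B$ be given by Fact \ref{morley-fact} with $\theta = \lambda^+$. The vocabulary is relational, so the universe of $B$ is $\{b_i : i \in I\}$. Let $B_t$ be the reduct of $B$ to the $t$-th copy of $\sigma$.

Fix $n \ge 1$. The $n$-element substructures of $B$ are all isomorphic to one and the same substructure of $A$. Hence for almost all $t$, \emph{every} $n$-element substructure of $B_t$ is in $\Test$. A countable union of sets of size at most $\lambda$ does not cover $\lambda^+$, so one $t$ works for all $n$. Then $B_t \in \Test$, contradicting the choice of $I$.
\end{proof}

\begin{defin}
Let $\chi(\Test)$ be the least cardinal $\mu > \lambda$ such that there is no $\Test$-approximation on a set of size $\mu$.
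\end{defin}

\begin{remark}\label{chi-rmk}
By Lemma \ref{upper}, $\chi(\Test) \le h(\lambda^+)$. Approximations restrict to subsets, so a set of size $\mu > \lambda$ carries a $\Test$-approximation if and only if $\mu < \chi(\Test)$.
\end{remark}

We now turn the cumulative hierarchy into a test class. Extensionality is not inherited by substructures, so we first Skolemize it.

\begin{defin}
Let $0 < \alpha < (2^\lambda)^+$, and fix distinct sets $z_\beta \subseteq \lambda$ for $\beta < \alpha$. Let $\sigma_0$ consist of a binary relation $E$, a binary function $d$, and unary predicates $Q_i$ for $i < \lambda$. Let $\mathcal{C}_\alpha$ be the class of $\sigma_0$-structures $A$ such that:
\begin{enumerate}
\item For each $x \in A$ there is $\rho(x) < \alpha$ with $\{i < \lambda : Q_i(x)\} = z_{\rho(x)}$.
\item If $x E y$, then $\rho(x) < \rho(y)$.
\item If $x \neq y$, then exactly one of $d(x,y) E x$ and $d(x,y) E y$ holds.
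\end{enumerate}
Let $\sigma$ have an $n$-ary relation symbol for each atomic $\sigma_0$-formula $\varphi(x_1, \ldots, x_n)$, $n \ge 1$. Here equalities and arbitrary terms are allowed. For a nonempty subset $Y$ of a $\sigma_0$-structure $A$, let $A\seq{Y}$ be the $\sigma$-structure on $Y$ in which each symbol is interpreted by its formula, evaluated in $A$.

Let $\Test_\alpha$ be the class of $\sigma$-structures each of whose finite substructures is isomorphic to some $A\seq{Y}$ with $A \in \mathcal{C}_\alpha$.
\end{defin}

\begin{lem}\label{test-size}
$\Test_\alpha$ is a test class, and the largest cardinality of a member of $\Test_\alpha$ is $|V_\alpha|$.
\end{lem}
\begin{proof}
Clearly $|\sigma| = \lambda$, and the first clause in the definition of a test class holds. If $A \in \mathcal{C}_\alpha$, then $E$ is well-founded and extensional, and the Mostowski collapse sends each $x$ to a set of rank at most $\rho(x)$. So $\|A\| \le |V_\alpha|$.

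The structure $A\seq{Y}$ determines the substructure of $A$ generated by $Y$, up to a unique isomorphism over $Y$. Hence the finite substructures of any $B \in \Test_\alpha$ give a directed system of members of $\mathcal{C}_\alpha$ and embeddings. Its limit is in $\mathcal{C}_\alpha$ and contains the universe of $B$. So $\|B\| \le |V_\alpha|$.

Finally, $V_\alpha$ itself is the universe of some $A \in \mathcal{C}_\alpha$: take $E$ to be membership, $\rho := \rk$, and $d(x,y) \in x \mathbin{\triangle} y$ for $x \neq y$. Then $A\seq{V_\alpha} \in \Test_\alpha$.
\end{proof}

\begin{lem}\label{lower}
If $\kappa \le 2^\lambda$ is a cardinal of cofinality $\lambda^+$, then $\chi(\Test_\kappa) > \beth_{\kappa^+}$.
\end{lem}
\begin{proof}
Let $\seq{f_\beta : \beta < \kappa^+}$ be given by Fact \ref{chain-fact}, and let $X := V_{\kappa^+}$. Choose $d : X^2 \to X$ with $d(x,y) \in x \mathbin{\triangle} y$ whenever $x \neq y$. For $t < \lambda^+$, let $A_t$ be the $\sigma_0$-structure on $X$ in which $E$ is membership, $d$ is as just chosen, and the predicates $Q_i$ are defined so that
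\[
\rho(x) = f_{\rk(x)}(t).
\]
Let $R_t := A_t\seq{X}$.

Fix a nonempty finite $u \subseteq X$, and let $C$ be its closure under $d$. This is a countable set which does not depend on $t$. If $x \in y$ are both in $C$, then $f_{\rk(x)} <^\ast f_{\rk(y)}$. There are only countably many such pairs, so $A_t \rest C \in \mathcal{C}_\kappa$ for almost all $t$. For these $t$ we have $R_t \rest u \in \Test_\kappa$. Thus $\seq{R_t : t < \lambda^+}$ is a $\Test_\kappa$-approximation on a set of size $\beth_{\kappa^+}$.
\end{proof}

\section{Arrays}

We now encode a family of $\sigma$-structures in such a way that the family is invisible when it has only $\lambda$ members. In this section and the next, we assume:

\begin{hypothesis}
$\Test$ is a test class in the vocabulary $\sigma$.
\end{hypothesis}

\begin{notation}\label{notation} \
\begin{enumerate}
\item For a set $X$, let $\At(X)$ be the set of tuples $(P, x_0, \ldots, x_{n-1})$, where $P \in \sigma$ is $n$-ary and $x_k \in X$ for $k < n$. We identify a $\sigma$-structure on $X$ with a function from $\At(X)$ to $2$.
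\item $J$ is the set of finite subsets of $\lambda$.
\item For $i < \lambda$, define $e_i : J \to 2$ by $e_i(s) = 1$ if and only if $i \notin s$. Let $W$ be the vector space of functions from $J$ to $2$ spanned by the $e_i$.
\item $\one : J \to 2$ is the constant function with value $1$.
\end{enumerate}
\end{notation}

\begin{remark}\label{one-rmk}
$|J| = |W| = \lambda$. Moreover $\one \notin W$, because $e_{i_1} + \cdots + e_{i_n}$ vanishes at $\{i_1, \ldots, i_n\}$.
\end{remark}

\begin{defin}\label{array-def}
Let $T \subseteq X$ be sets with $|T| \ge \lambda$ and $|X \setminus T| \ge \lambda$, and let $R : \At(X) \times T \to 2$. We write $R_t$ for the $\sigma$-structure $R(\cdot, t)$ on $X$. The universe of the structure $M(X,T,R)$ is the disjoint union of $X$ and the following three sets, where $a \in \At(X)$, $s \in J$, and $t \in T$:
\begin{enumerate}
\item The \emph{bits} $(a,s,t,\varepsilon)$, for $\varepsilon \in 2$. Such a bit has \emph{address} $(a,s,t)$.
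\item The \emph{rows} $(a,s,f)$, for $f : T \to 2$ with finite support. Such a row has address $(a,s)$.
\item The \emph{columns} $(a,t,g)$, for $g \in R(a,t) \cdot \one + W$. Such a column has address $(a,t)$.
\end{enumerate}
The row $(a,s,f)$ \emph{passes through} the bits $(a,s,t,f(t))$, $t \in T$. The column $(a,t,g)$ passes through the bits $(a,s,t,g(s))$, $s \in J$.

The vocabulary $\tau$ is relational. It has unary predicates for $X$, $T$, the bits, the rows, and the columns, and a binary relation for ``passes through''. It also records addresses. If $a = (P, x_0, \ldots, x_{n-1})$, then $P$ and $s$ are recorded by unary predicates (one for each member of $\sigma$ and of $J$), while $x_k$ and $t$ are recorded by binary relations (one for each $k < \omega$, and one more). There are no other symbols.

An \emph{array} is a $\tau$-structure isomorphic to some $M(X,T,R)$.
\end{defin}

Note that $|\tau| = \lambda$ and $\|M(X,T,R)\| = |X|$. For an array $M$, we write $X^M$ and $T^M$ for the two distinguished sets.

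The value $\varepsilon$ of a bit is not part of the structure. What the structure does record is the following. There are exactly two bits at each address. A row or a column is determined by the bits it passes through. The rows at $(a,s)$ form a coset of the finitely supported functions on $T$, and the columns at $(a,t)$ form a coset of $W$. To recover $R$ one has to decide which bits are zero.

\begin{defin}
An \emph{origin} of an array $M$ is a choice $z$ of one bit $z(a,s,t)$ at each address $(a,s,t)$ such that:
\begin{enumerate}
\item[(O1)] For each $(a,s)$, some row at $(a,s)$ passes through $z(a,s,t)$ for every $t$.
\item[(O2)] For each $(a,t)$, either some column at $(a,t)$ passes through $z(a,s,t)$ for every $s$, or some column at $(a,t)$ passes through $z(a,s,t)$ for no $s$.
\end{enumerate}
We set $R^z(a,t) := 0$ in the first case of (O2), and $R^z(a,t) := 1$ in the second. The two cases are exclusive by Remark \ref{one-rmk}.
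\end{defin}

\begin{remark}\label{origin-rmk}
The bits $(a,s,t,0)$ form an origin $z$ of $M(X,T,R)$, and $R^z = R$. Conversely, let $z$ be an origin of an array $M$. Give the bits chosen by $z$ the value $0$ and the others the value $1$. By (O1) the rows at each address become exactly the finitely supported functions, and by (O2) the columns at $(a,t)$ become the coset $R^z(a,t) \cdot \one + W$. This identifies $M$ with $M(X^M, T^M, R^z)$.
\end{remark}

The next two lemmas say that a change of origin can alter $R(a, \cdot)$ in $\lambda$ places, and in no more.

\begin{lem}\label{two-origins}
Let $z$ and $z'$ be origins of an array $M$, and let $u \subseteq X^M$ be finite and nonempty. Then $R^z_t \rest u = R^{z'}_t \rest u$ for almost all $t \in T^M$.
\end{lem}
\begin{proof}
By (O1), for each $(a,s)$ there are only finitely many $t$ with $z(a,s,t) \neq z'(a,s,t)$. Since $|\At(u) \times J| = \lambda$, almost every $t$ satisfies $z(a,s,t) = z'(a,s,t)$ for all $a \in \At(u)$ and all $s \in J$. For such $t$ and all $a \in \At(u)$ we get $R^z(a,t) = R^{z'}(a,t)$.
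\end{proof}

\begin{lem}[The hiding lemma]\label{hiding}
If $|T| = \lambda$, then $M(X,T,R) \cong M(X,T,0)$.
\end{lem}
\begin{proof}
Fix an injection $\iota : T \to \lambda$ and set
\[
c(a,s,t) := \begin{cases} R(a,t) & \text{if } \iota(t) \in s, \\ 0 & \text{otherwise.} \end{cases}
\]
Since $s$ is finite, $c(a,s,\cdot)$ has finite support. On the other hand,
\[
c(a,\cdot,t) = R(a,t) \cdot (\one + e_{\iota(t)}) \in R(a,t) \cdot \one + W.
\]
Consider the map which is the identity on $X$ and sends
\begin{align*}
(a,s,t,\varepsilon) &\mapsto (a,s,t,\varepsilon + c(a,s,t)), \\
(a,s,f) &\mapsto (a,s,f + c(a,s,\cdot)), \\
(a,t,g) &\mapsto (a,t,g + c(a,\cdot,t)).
\end{align*}
By the first observation it permutes the rows at each address. By the second it carries the columns of $M(X,T,R)$ onto those of $M(X,T,0)$. It preserves addresses and the relation ``passes through'', so it is an isomorphism.
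\end{proof}

An inclusion of arrays carries more information than either array does alone, because the old rows can select a bit at each new $t$.

\begin{defin}\label{read-def}
Let $M \subseteq N$ be arrays, $a \in \At(X^M)$, and $t \in T^N \setminus T^M$. The pair $(M,N)$ is \emph{readable at $(a,t)$} if:
\begin{enumerate}
\item For each $s \in J$, all the rows of $M$ at $(a,s)$ pass, in $N$, through the same bit $b(a,s,t)$ at the address $(a,s,t)$.
\item Either some column of $N$ at $(a,t)$ passes through $b(a,s,t)$ for every $s$, or some column of $N$ at $(a,t)$ passes through $b(a,s,t)$ for no $s$.
\end{enumerate}
The \emph{reading} $r^{M,N}(a,t)$ is $0$ in the first case of (2), and $1$ in the second.

The pair is \emph{readable} if it is readable at all such $(a,t)$. In that case $r_t^{M,N} := r^{M,N}(\cdot,t)$ is a $\sigma$-structure on $X^M$, for each $t \in T^N \setminus T^M$.
\end{defin}

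This definition does not mention origins, so it is invariant under isomorphisms of pairs.

\begin{lem}\label{triple}
Let $M_0 \subseteq M_1 \subseteq M_2$ be arrays and let $a \in \At(X^{M_0})$.
\begin{enumerate}
\item\label{triple-1} Let $t \in T^{M_1} \setminus T^{M_0}$. Then $(M_0,M_1)$ is readable at $(a,t)$ if and only if $(M_0,M_2)$ is, and the readings agree.
\item\label{triple-2} Let $t \in T^{M_2} \setminus T^{M_1}$. If $(M_1,M_2)$ is readable at $(a,t)$, then so is $(M_0,M_2)$, and the readings agree.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), $M_1$ and $M_2$ have the same two bits at each address $(a,s,t)$. They also have the same columns at $(a,t)$, since a coset of $W$ which is contained in another coset of $W$ is equal to it. So the two instances of Definition \ref{read-def} speak about the same elements.

For (2), the rows of $M_0$ at $(a,s)$ form a nonempty subset of the rows of $M_1$ at $(a,s)$. So they select the same bit $b(a,s,t)$.
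\end{proof}

\begin{lem}\label{restrict}
Let $N = M(X,T,R)$, and let $Y \subseteq X$ satisfy $|Y \cap T| \ge \lambda$ and $|Y \setminus T| \ge \lambda$. Let $N_Y$ be the substructure of $N$ consisting of:
\begin{enumerate}
\item The set $Y$.
\item The bits and columns with $a \in \At(Y)$ and $t \in Y \cap T$.
\item The rows $(a,s,f)$ with $a \in \At(Y)$ and $f$ supported in $Y \cap T$.
\end{enumerate}
Then $N_Y \cong M(Y, Y \cap T, R \rest (\At(Y) \times (Y \cap T)))$. The pair $(N_Y, N)$ is readable, and $r_t^{N_Y,N} = R_t \rest Y$ for all $t \in T \setminus Y$.
\end{lem}
\begin{proof}
The isomorphism restricts each $f$ to $Y \cap T$. If $t \in T \setminus Y$, then every row of $N_Y$ at $(a,s)$ passes through $(a,s,t,0)$. The column $(a,t,R(a,t) \cdot \one)$ shows that the reading is $R(a,t)$.
\end{proof}

\begin{lem}\label{union}
Let $\seq{M_i : i < \delta}$, $\delta > 0$, be a $\subseteq$-increasing chain of arrays such that $(M_i,M_j)$ is readable for all $i < j$. Then $M := \bigcup_{i < \delta} M_i$ is an array and each pair $(M_i,M)$ is readable. Moreover, $M$ has an origin $z$ such that for every $i < \delta$:
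\begin{enumerate}
\item $z$ restricts to an origin of $M_i$.
\item $R^z_t \rest X^{M_i} = r_t^{M_i,M}$ for all $t \in T^M \setminus T^{M_i}$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $X_i, T_i$ for $X^{M_i}, T^{M_i}$, and let $X, T$ be their unions. Choose an arbitrary origin $z_i$ of each $M_i$. For $a \in \At(X)$, let $i(a)$ be least such that $a \in \At(X_{i(a)})$. Define $z(a,s,t)$ as follows:
\begin{itemize}
\item If $t \in T_{i(a)}$, it is $z_{i(a)}(a,s,t)$.
\item If $t \notin T_{i(a)}$, it is the bit at $(a,s,t)$ through which all the rows of $M_{i(a)}$ at $(a,s)$ pass. This bit exists by readability.
\end{itemize}

We check that $z$ restricts to an origin of each $M_j$. Let $a \in \At(X_j)$, so that $i(a) \le j$. Let $w_{a,s}$ be the row of $M_{i(a)}$ witnessing (O1) for $z_{i(a)}$. By construction, $w_{a,s}$ passes through $z(a,s,t)$ for every $t \in T$. This gives (O1). Condition (O2) holds for $t \in T_{i(a)}$ because $z_{i(a)}$ is an origin, and for $t \in T_j \setminus T_{i(a)}$ because $(M_{i(a)},M_j)$ is readable.

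A column witnessing (O2) in $M_j$ also witnesses it in all later members of the chain. So there is a single function $R : \At(X) \times T \to 2$ such that Remark \ref{origin-rmk} identifies each $M_j$ with $M(X_j, T_j, R \rest (\At(X_j) \times T_j))$.

Let $a \in \At(X_j)$ and $t \in T \setminus T_j$. By readability, all the rows of $M_j$ at $(a,s)$ pass through the same bit at $(a,s,t)$. One of these rows is $w_{a,s}$, so this bit is $z(a,s,t)$. In other words, the inclusions extend rows by zero. Hence the identifications combine to an isomorphism of $M$ with $N := M(X,T,R)$ which carries each $M_j$ onto $N_{X_j}$. The remaining claims follow from Lemma \ref{restrict}.
\end{proof}

\section{Building the AEC}

\begin{defin}\label{k-def}
We define $\K = \K_\Test$ as follows.
\begin{enumerate}
\item An array $M$ is in $\K$ if it has an origin $z$ such that, for every nonempty finite $u \subseteq X^M$, we have $R^z_t \rest u \in \Test$ for almost all $t \in T^M$.
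\item For $M, N \in \K$, we let $M \lea N$ if $M \subseteq N$, the pair $(M,N)$ is readable, and $r_t^{M,N} \in \Test$ for \emph{every} $t \in T^N \setminus T^M$.
\end{enumerate}
\end{defin}

\begin{remark}\label{k-rmk}
By Lemma \ref{two-origins}, if the condition in (1) holds for one origin then it holds for all origins. It is vacuous when $|T^M| = \lambda$.
\end{remark}

\begin{thm}\label{aec-thm}
$\K_\Test$ is an AEC and $\LS(\K_\Test) = \lambda$.
\end{thm}
\begin{proof}
Invariance under isomorphisms, reflexivity, and antisymmetry are clear.

\underline{Transitivity}: Let $M_0 \lea M_1 \lea M_2$ and $t \in T^{M_2} \setminus T^{M_0}$. If $t \in T^{M_1}$, then by Lemma \ref{triple}(\ref{triple-1}) the structure $r_t^{M_0,M_2}$ is defined and equals $r_t^{M_0,M_1}$, which is in $\Test$. Otherwise, by Lemma \ref{triple}(\ref{triple-2}), it is defined and is a substructure of $r_t^{M_1,M_2}$. So it is in $\Test$ again.

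\underline{Coherence}: Let $M_0 \subseteq M_1 \lea M_2$ and $M_0 \lea M_2$. For $t \in T^{M_1} \setminus T^{M_0}$, Lemma \ref{triple}(\ref{triple-1}) shows that $r_t^{M_0,M_1}$ is defined and equals $r_t^{M_0,M_2}$, which is in $\Test$.

\underline{Chain axioms}: Let $\seq{M_i : i < \delta}$ be $\lea$-increasing, with union $M$. By Lemma \ref{union}, $M$ is an array and each pair $(M_i,M)$ is readable. Let $z$ be the origin given by that lemma. If $t \in T^M \setminus T^{M_i}$, pick $j$ with $t \in T^{M_j}$. By Lemma \ref{triple}(\ref{triple-1}),
\begin{equation}\label{eq-read}
R^z_t \rest X^{M_i} = r_t^{M_i,M} = r_t^{M_i,M_j} \in \Test.
\end{equation}

Let $u \subseteq X^M$ be finite and nonempty, and pick $i$ with $u \subseteq X^{M_i}$. By (\ref{eq-read}), $R^z_t \rest u \in \Test$ for all $t \in T^M \setminus T^{M_i}$. The same holds for almost all $t \in T^{M_i}$, since $M_i \in \K$ and $z$ restricts to an origin of $M_i$ (Remark \ref{k-rmk}). Thus $M \in \K$, and (\ref{eq-read}) says that $M_i \lea M$.

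Suppose in addition that $M_i \lea N$ for all $i < \delta$. Let $t \in T^N \setminus T^M$ and $a \in \At(X^M)$, say $a \in \At(X^{M_i})$. Any two rows of $M$ at $(a,s)$ lie in a common $M_j$, so they pass through the same bit at $(a,s,t)$. This is the bit selected by the rows of $M_i$. Hence $(M,N)$ is readable at $(a,t)$, with the same reading as $(M_i,N)$. Therefore $r_t^{M,N}$ is the union of the chain $\seq{r_t^{M_i,N} : i < \delta}$ of members of $\Test$, so it is in $\Test$. This proves that $M \lea N$.

\underline{Löwenheim-Skolem-Tarski axiom}: Let $N \in \K$ and let $A$ be a subset of $N$. We may assume that $N = M(X,T,R)$. For nonempty finite $u \subseteq X$, the set
\[
S_u := \{t \in T : R_t \rest u \notin \Test\}
\]
has size at most $\lambda$. Closing off in $\omega$ steps, find $Y \subseteq X$ of size at most $|A| + \lambda$ such that:
\begin{enumerate}
\item $|Y \cap T| \ge \lambda$ and $|Y \setminus T| \ge \lambda$.
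\item $Y$ contains $A \cap X$, the members of $X$ occurring in addresses of elements of $A$, and the supports of the rows in $A$.
\item $S_u \subseteq Y$ for every nonempty finite $u \subseteq Y$.
\end{enumerate}
By Lemma \ref{restrict}, $N_Y$ is a member of $\K$ of size $|Y|$, and by (2) it contains $A$. If $t \in T \setminus Y$, then by (3) every finite substructure of $r_t^{N_Y,N} = R_t \rest Y$ is in $\Test$. So $N_Y \lea N$. This shows that $\LS(\K) \le \lambda$, and equality holds since $|\tau| = \lambda$.
\end{proof}

\section{The categoricity spectrum}

We can compute the categoricity spectrum of $\K_\Test$ exactly.

\begin{thm}\label{spectrum}
For every test class $\Test$, $\Cat(\K_\Test) = \{\lambda\} \cup [\chi(\Test), \infty)$.
\end{thm}
\begin{proof}
Fix $\mu \ge \lambda$. An array of size $\mu$ with $|T| = \lambda$ has $|X \setminus T| = \mu$. Such arrays exist, they belong to $\K_\Test$ by Remark \ref{k-rmk}, and any two are isomorphic by Lemma \ref{hiding}. Hence $\K_\Test$ is categorical in $\mu$ if and only if it has no member of size $\mu$ with $|T| > \lambda$. In particular it is categorical in $\lambda$.

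Now let $\mu > \lambda$. If $M(X,T,R) \in \K_\Test$ has size $\mu$ and $|T| > \lambda$, then the structures $R_t$, for $t$ in a subset of $T$ of size $\lambda^+$, form a $\Test$-approximation on $X$. Conversely, suppose we are given a $\Test$-approximation on a set $X$ of size $\mu$. Reindex it as $\seq{R_t : t \in T}$, where $T \subseteq X$ has size $\lambda^+$ and $|X \setminus T| \ge \lambda$. Then $M(X,T,R)$ is a member of $\K_\Test$ of size $\mu$ with $|T| > \lambda$. By Remark \ref{chi-rmk}, $\K_\Test$ is therefore categorical in $\mu$ exactly when $\mu \ge \chi(\Test)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\K := \K_{\Test_\kappa}$ and $\chi := \chi(\Test_\kappa)$. By Lemma \ref{test-size} and Theorems \ref{aec-thm} and \ref{spectrum}, $\K$ is an AEC with $\LS(\K) = \lambda$ and $\Cat(\K) = \{\lambda\} \cup [\chi,\infty)$. By Lemmas \ref{lower} and \ref{upper}, $\beth_{\kappa^+} < \chi \le h(\lambda^+)$.
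\end{proof}

\begin{cor}\label{fail-cor}
If $\cf(2^\lambda) = \lambda^+$, then Conjecture \ref{conj} fails at $\lambda$. In fact there is an AEC with Löwenheim-Skolem-Tarski number $\lambda$ which is categorical in every $\mu \ge h(\lambda^+)$ and in no $\mu \in (\lambda, h(\lambda)]$.
\end{cor}
\begin{proof}
Apply Theorem \ref{main} with $\kappa = 2^\lambda$, so that $\beth_{\kappa^+} = h(\lambda)$.
\end{proof}

For $\lambda = \aleph_0$ this recovers the theorem of \cite{oai-ch}, and extends it to the case where the continuum is any cardinal of cofinality $\aleph_1$.

\begin{proof}[Proof of Corollary \ref{main-cor}]
Case (1) is contained in Corollary \ref{fail-cor}. For the others, we find instances of GCH. By Solovay's theorem \cite{solovay}, $2^\lambda = \lambda^+$ for every singular strong limit $\lambda$ above a strongly compact cardinal. If $0^\sharp$ does not exist, then by Jensen's covering theorem $2^\lambda = \lambda^+$ for every singular strong limit $\lambda$ \cite[Chapter 18]{jech}. The proper forcing axiom implies $2^{\aleph_0} = 2^{\aleph_1} = \aleph_2$ \cite[Chapter 31]{jech}, so in that case the conjecture fails at $\aleph_1$.
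\end{proof}

\begin{remark}
Conjecture \ref{conj} thus implies that GCH fails at every infinite cardinal, and so that the singular cardinal hypothesis fails. By Gitik's theorem \cite{gitik}, its consistency strength is at least that of a measurable cardinal $\kappa$ of Mitchell order $\kappa^{++}$.
\end{remark}

\section{Some auxiliary results}\label{aux-sec}

\subsection{Amalgamation and joint embedding}

A much simpler use of test classes answers the question in \cite[Remark 9.11]{vasey}. We make the atomic facts of a structure into elements, and allow in addition the models in which all facts and their negations are present.

\begin{thm}\label{jep-thm}
Let $\lambda + \omega^2 \le \alpha < (2^\lambda)^+$. There is an AEC $\K$ with amalgamation, joint embedding, and no maximal models such that $\LS(\K) = \lambda$ and $\Cat(\K) = (\beth_\alpha, \infty)$.
\end{thm}
\begin{proof}
Let $\sigma$ be the vocabulary of $\Test_\alpha$. For a set $X$ with $|X| \ge \lambda$ and $S \subseteq \At(X) \times 2$, let $N(X,S)$ have as its universe the disjoint union of $X$ and $S$. Its vocabulary has a predicate for $X$. For each $(a,\varepsilon) \in S$, it records $a$ as in Definition \ref{array-def} and $\varepsilon$ by a unary predicate. Call $N(X,S)$ \emph{full} if $S = \At(X) \times 2$, and \emph{partial} if $S$ is the graph of a member of $\Test_\alpha$ with universe $X$. Let $\K$ consist of the isomorphic copies of the full and the partial structures, ordered by substructure.

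Up to isomorphism, a substructure of $N(X,S)$ which lies in $\K$ has the form $N(X',S')$ with $X' \subseteq X$ and $S' \subseteq S$. A union of a chain of partial structures is partial, since $\Test_\alpha$ is closed under unions of chains. Any other chain is eventually full, and its union is full. Restricting to a subset of $X$ of size at least $\lambda$ preserves both kinds. Coherence and the last chain axiom are automatic for the substructure relation. So $\K$ is an AEC with $\LS(\K) = \lambda$.

Any two members $N(X_1,S_1)$ and $N(X_2,S_2)$ are substructures of the full structure on any set containing $X_1 \cup X_2$. This gives amalgamation, joint embedding, and no maximal models.

In each cardinal $\mu \ge \lambda$ there is exactly one full structure up to isomorphism. By Lemma \ref{test-size}, there is a partial one if and only if $\mu \le |V_\alpha| = \beth_\alpha$.
\end{proof}

Under GCH, the role of amalgamation is now the same at every $\lambda$. With amalgamation, the threshold $h(\lambda)$ works \cite[Corollary 11.3]{vasey}, and adding joint embedding does not lower it (Theorem \ref{jep-thm}). Without amalgamation it does not work (Corollary \ref{fail-cor}).

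\subsection{The limits of the method}

If $2^\lambda = 2^{\lambda^+}$, then $h(\lambda) = h(\lambda^+)$, so none of the classes $\K_\Test$ is a counterexample. This is not an accident of our coding. Let $Q$ be the quantifier ``there exist more than $\lambda$ many''. Our two models of size $h(\lambda)$ are distinguished by the sentence $Qx\, T(x)$, and the following standard application of Morley's method rules out any distinction of this kind from $h(\lambda^+)$ on.

\begin{lem}\label{limit-lem}
Let $\K$ be an AEC with $\LS(\K) = \lambda$ which is categorical in some $\mu > \lambda$. Then all members of $\K$ of size at least $h(\lambda^+)$ satisfy the same sentences of $\Ll_{\lambda^+,\omega}(Q)$.
\end{lem}
\begin{proof}
Let $M \in \K$ have size at least $h(\lambda^+)$, and let $M \models \varphi$. It suffices to show that the model of size $\mu$ satisfies $\varphi$.

By Shelah's presentation theorem \cite[I.1.9]{shbook}, $M$ has an expansion by $\lambda$ functions with this property: any structure all of whose finitely generated substructures embed into the expansion has its reduct in $\K$. Expand further by a predicate for each subformula of $\varphi$ and by Skolem functions for the first-order quantifiers. For each subformula $Qy\,\psi(\bar{x},y)$, add $\lambda^+$ functions of $\bar{x}$ giving distinct witnesses when it holds, and $\lambda$ functions listing all the witnesses when it fails.

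The resulting vocabulary has size at most $\lambda^+$. Fact \ref{morley-fact} gives a structure $B$ of size $\mu$ whose finitely generated substructures embed into this expansion. The reduct of $B$ is in $\K$, and by induction on subformulas each new predicate defines its subformula in $B$. So $B \models \varphi$.
\end{proof}

A refutation of Conjecture \ref{conj} at a cardinal $\lambda$ with $2^\lambda = 2^{\lambda^+}$ would therefore need models that this logic cannot separate.

\begin{question}
Does Conjecture \ref{conj} hold for AECs with $\LS(\K) = \lambda$ when $2^\lambda = 2^{\lambda^+}$? Is Conjecture \ref{conj} consistent relative to large cardinals?
\end{question}

\begin{thebibliography}{Mor65b}

\bibitem[Bon14]{boney}
Will Boney, \emph{Tameness from large cardinal axioms}, The Journal of Symbolic Logic \textbf{79} (2014), no.~4, 1092--1119.

\bibitem[FW91]{fw}
Matthew Foreman and W.~Hugh Woodin, \emph{The generalized continuum hypothesis can fail everywhere}, Annals of Mathematics \textbf{133} (1991), 1--35.

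\bibitem[Git91]{gitik}
Moti Gitik, \emph{The strength of the failure of the singular cardinal hypothesis}, Annals of Pure and Applied Logic \textbf{51} (1991), 215--240.

\bibitem[HS90]{hs}
Bradd Hart and Saharon Shelah, \emph{Categoricity over $P$ for first order $T$ or categoricity for $\phi \in L_{\omega_1,\omega}$ can stop at $\aleph_k$ while holding for $\aleph_0, \ldots, \aleph_{k-1}$}, Israel Journal of Mathematics \textbf{70} (1990), 219--235.

\bibitem[Jec03]{jech}
Thomas Jech, \emph{Set theory}, 3rd ed., Springer-Verlag, 2003.

\bibitem[Mor65a]{morley}
Michael Morley, \emph{Categoricity in power}, Transactions of the American Mathematical Society \textbf{114} (1965), 514--538.

\bibitem[Mor65b]{morley-omit}
Michael Morley, \emph{Omitting classes of elements}, The theory of models, North-Holland, 1965, pp.~265--273.

\bibitem[MS90]{makkai-shelah}
Michael Makkai and Saharon Shelah, \emph{Categoricity of theories in $L_{\kappa,\omega}$, with $\kappa$ a compact cardinal}, Annals of Pure and Applied Logic \textbf{47} (1990), 41--97.

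\bibitem[Ope26a]{oai-ch}
OpenAI, \emph{A CH obstruction to a prescribed categoricity threshold}, preprint, September 2026. URL: \url{https://github.com/openai/math}.

\bibitem[Ope26b]{oai-eventual}
OpenAI, \emph{Eventual categoricity for abstract elementary classes}, preprint, September 2026. URL: \url{https://github.com/openai/math}.

\bibitem[She87]{sh88}
Saharon Shelah, \emph{Classification of non elementary classes II. Abstract elementary classes}, Classification theory (Chicago, IL, 1985), Lecture Notes in Mathematics, vol.~1292, Springer-Verlag, 1987, pp.~419--497.

\bibitem[She90]{shc}
Saharon Shelah, \emph{Classification theory and the number of non-isomorphic models}, 2nd ed., North-Holland, 1990.

\bibitem[She99]{sh394}
Saharon Shelah, \emph{Categoricity for abstract classes with amalgamation}, Annals of Pure and Applied Logic \textbf{98} (1999), 261--294.

\bibitem[She00]{sh702}
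Saharon Shelah, \emph{On what I do not understand (and have something to say), model theory}, Mathematica Japonica \textbf{51} (2000), 329--377.

\bibitem[She09]{shbook}
Saharon Shelah, \emph{Classification theory for abstract elementary classes}, Studies in Logic, vol.~18, College Publications, 2009.

\bibitem[Sol74]{solovay}
Robert~M. Solovay, \emph{Strongly compact cardinals and the GCH}, Proceedings of the Tarski Symposium, American Mathematical Society, 1974, pp.~365--372.

\bibitem[SV24]{shva}
Saharon Shelah and Sebastien Vasey, \emph{Categoricity and multidimensional diagrams}, Journal of the European Mathematical Society \textbf{26} (2024), no.~7, 2301--2372.

\bibitem[Vas19]{vasey}
Sebastien Vasey, \emph{The categoricity spectrum of large abstract elementary classes}, Selecta Mathematica \textbf{25} (2019), article 65. arXiv:1805.04068.

\end{thebibliography}

\end{document}
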